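\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bfF}{\mathbf{F}}
\newcommand{\bfO}{\mathbf{O}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\cent}[2]{\mathbf{C}_{#1}(#2)}
\newcommand{\norm}[2]{\mathbf{N}_{#1}(#2)}
\renewcommand{\labelenumi}{\upshape (\roman{enumi})}

\begin{document}

\title[Fixed Points on Chief Factors]{Fixed Points on Chief Factors and Two Problems of Thompson and Hartley}
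\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Thompson's conjecture that the $p$-length of a finite $p$-solvable group is bounded in terms of the order of any $p$-subgroup that lies in a unique Sylow $p$-subgroup. The same method solves a problem of Hartley: the Fitting height of a finite solvable group is bounded in terms of the order of the centralizer of any one element.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, let $p$ be a prime, and let $A$ be a $p$-subgroup that lies in only one Sylow $p$-subgroup of $G$. More than fifty years ago, J.~G. Thompson conjectured that if $G$ is $p$-solvable, then its $p$-length $l_p(G)$ is bounded in terms of $|A|$. In \cite{R}, A. Rae proved this for odd $p$, and also for cyclic $A$. The generators of such cyclic subgroups are the \emph{picky} elements of recent work on character values, and in that context A. Moret\'o \cite[\S 2]{M} records the case of non-cyclic $2$-groups as open. We prove the conjecture by an argument that treats all primes alike.

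\begin{thmA}
Let $G$ be a finite $p$-solvable group, and let $A$ be a $p$-subgroup contained in a unique Sylow $p$-subgroup of $G$. Then $l_p(G)\le 20000\,|A|$.
\end{thmA}

Our approach has some resemblance to the method that R.~M. Guralnick, G. Navarro and P.~H. Tiep \cite{GNT} apply to groups with odd Sylow normalizers. They turn the hypothesis on a Sylow subgroup into a restriction on fixed points in a section of $G$. Then they produce a forbidden fixed point by multiplying the conjugates of a local one over a transversal. Thompson's hypothesis is also such a restriction: it gives $\cent WA=0$ for many chief factors $W$. The product over a transversal yields a non-trivial fixed point if $W$ has a direct factor which each element of $A$ either centralizes or moves to an independent factor. An abelian chief factor need not have such a direct factor. However, we show that an averaging argument works in all but boundedly many layers of $G$.

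The averaging argument gives fixed spaces of large dimension, and this has a second consequence. B. Hartley asked whether the Fitting height $h(G)$ of a finite solvable group $G$ is bounded in terms of the order of the centralizer of one element (see \cite[Problem 13.8(a)]{KN} and \cite{K}). Equivalently, is it bounded in terms of the order of an automorphism and the number of its fixed points? This is known for coprime automorphisms \cite{Th,Tu,HI}, for fixed-point-free automorphisms \cite{D}, and for automorphisms whose order has at most two prime divisors \cite{HT,K}. As far as we know, the general case has remained open.

\begin{thmB}
Let $G$ be a finite solvable group, let $x\in G$, and put $m=|\cent Gx|$. Then
$$h(G)\le 40000\,o(x)\log_2 m\le 40000\,m\log_2 m .$$
\end{thmB}

It follows that a periodic locally solvable group having an element with finite centralizer has a finite normal series with locally nilpotent factors (Corollary \ref{locfin}).

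Theorems A and B do not depend on the Classification of Finite Simple Groups. Moret\'o \cite[\S 2]{M} also asks for a precise form of Rae's theorem on picky elements in arbitrary finite groups. Using the Classification, we obtain the following.

\begin{thmC}
There is an absolute constant $c$ with the following property. Let $G$ be a finite group, and let $A$ be a $p$-subgroup contained in a unique Sylow $p$-subgroup of $G$. If $p$ is odd or $A$ is cyclic, then $G$ has a normal series of length at most $c|A|^2$ in which each factor is a $p$-group, a $p'$-group, or a direct product of non-abelian simple groups.
\end{thmC}

We do not know whether Theorem C holds for non-cyclic $2$-groups $A$. We have not tried to optimize the constants. For cyclic $A$, Rae's bound is logarithmic in $|A|$, and we leave open whether such a bound holds in Theorem A in general.

\section{Proofs of Theorems A and B}

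Groups are finite, except in Corollary \ref{locfin}. Chief factors are regarded as right modules over their prime fields. We write $\bfF_k(G)$ for the terms of the upper Fitting series, with $\bfF_0(G)=1$.

We use a variant of the Fitting chains of \cite{D} and the towers of \cite{Tu}. Consider a chain
$$B_1<N_1\le B_2<N_2\le\cdots\le B_n<N_n$$
of normal subgroups of $G$ whose \emph{layers} $N_i/B_i$ are nilpotent. Let $\cW_i$ be the set of composition factors of the $G$-module $N_i/N_i'B_i$. We call the chain a \emph{tower of length $n$} if, for each $i<n$, every $W\in\cW_i$ is centralized by $B_{i+1}$ but not by $N_{i+1}$.

In a tower, for $i<n$ and $W\in\cW_i$, the image of $N_{i+1}$ in the irreducible group $G/\cent GW$ is a non-trivial nilpotent normal subgroup. Hence
\begin{equation}\label{cop}
\text{this image has order prime to } |W|,\quad\text{and}\quad \cent W{N_{i+1}}=0 .
\end{equation}
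Given $A\le G$, we say that an index $i<n$ is \emph{$A$-deficient} if every $W\in\cW_i$ satisfies
$$\gcd(|W|,|A|)=1\qquad\text{and}\qquad \dim\cent WA\le\frac{\dim W}{2|A|}.$$

Both theorems are deduced from the next statement, whose proof occupies Section 3.

\begin{thm}\label{main}
Let $G$ be a solvable group with a tower, and let $A$ be any subgroup of $G$. Then fewer than $20000\,|A|$ indices are $A$-deficient.
\end{thm}

We first express Thompson's hypothesis in terms of fixed points.

\begin{lem}\label{unique}
Suppose that $P$ is the only Sylow $p$-subgroup of $G$ containing $A$.
\begin{enumerate}
\item If $A\le T\le G$ and $K\trianglelefteq T$, then $AK/K$ lies in a unique Sylow $p$-subgroup of $T/K$.
\item If $W$ is a chief factor of $G$ of order prime to $p$, then $\cent WA=\cent WP$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Every $p$-subgroup containing $A$ lies in $P$. Suppose that $R/K\in\Syl_p(T/K)$ contains $AK/K$. A Sylow $p$-subgroup of $R$ containing $A$ lies in $P\cap T$, and so $R=(P\cap T)K$.

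(ii) By (i) we may assume that $W\trianglelefteq G$. If $y\in\cent WA$, then $A\le P^y$, so $y$ normalizes $P$. Thus $[P,y]\le P\cap W=1$.
\end{proof}

\begin{lem}\label{ptower}
Let $G$ be $p$-solvable of $p$-length $l\ge1$, and let $P\in\Syl_p(G)$. There is a subgroup $T\ge P\bfO_{p'}(G)$ such that $T/\bfO_{p'}(G)$ is solvable and has a tower of length $2l-1$ whose $k$-th layer is a $p$-group for odd $k$ and a $p'$-group for even $k$.
\end{lem}

\begin{proof}
Put $K_0=\bfO_{p'}(G)$, $E_i/K_{i-1}=\bfO_p(G/K_{i-1})$ and $K_i/E_i=\bfO_{p'}(G/E_i)$, so that $K_l=G$. By \cite[Lemma 1.2.3]{HH}, the groups $E_i/K_{i-1}$ and $K_i/E_i$ contain their centralizers in $G/K_{i-1}$ and $G/E_i$, respectively.

By descending induction on $i\le l-1$, we construct $T_i\ge PK_i$ such that $T_i/K_i$ is solvable and has a tower of the required kind, of length $2(l-i)-1$, with first layer of the form $N/K_i$. We start with $T_{l-1}=N=E_l$, and $T_0$ will be the desired subgroup.

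Suppose that $T_i$ and $N$ are given, with $i\ge1$. Let $S=P\cap N$, so that $N=SK_i>K_i$. Use bars for images modulo $E_i$. Then $S$ does not centralize $\bar K_i$. Choose a subgroup $T$ minimal subject to
$$PE_i\le T\le T_i,\qquad TK_i=T_i,\qquad [\bar T\cap\bar K_i,\bar S]\ne1,$$
and put $L=T\cap K_i$.

For each prime $r$, let $\bar L_r$ be a $P$-invariant Sylow $r$-subgroup of the $p'$-group $\bar L$. If $S$ does not centralize $\bar L_r$, then the Frattini argument and the minimality of $T$ give $\bar L_r\trianglelefteq\bar T$. This happens for at least one $r$. Let $\bar F$ be the product of the subgroups $\bar L_r$ not centralized by $S$; it is nilpotent. For every other $r$, the same argument gives $\bar T=\bar F\,\norm{\bar T}{\bar L_r}$. Hence $\bar L/\bar F$ is nilpotent and centralized by $S$. Since $T/L\cong T_i/K_i$, the group $T/K_{i-1}$ is solvable.

Define $Y\ge E_i$ by $\bar Y=[\bar L,\bar S]$. Then $1<\bar Y\le\bar F$, and $\bar Y=[\bar Y,\bar S]$ by coprime action. As $LS=T\cap N\trianglelefteq T$ and $\bar Y\bar S=\bfO^{p'}(\bar L\bar S)$, both $YS$ and $Y$ are normal in $T$. Moreover, $YS/Y$ is $T$-isomorphic to $N/K_i$.

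Let $Y_0$ be a complement to $E_i/K_{i-1}$ in $Y/K_{i-1}$, and put
$$X/K_{i-1}=[E_i/K_{i-1},Y_0]\ne1 .$$
By the conjugacy of complements, $X\trianglelefteq T$. By coprime action, $Y_0$ centralizes no non-trivial invariant section of the abelianization of $X/K_{i-1}$, and the same holds for $S$ and $\bar Y$. Also, $E_i$ centralizes the chief factors of $T$ in $X/K_{i-1}$, and $Y$ centralizes those in $\bar Y$.

So $T/K_{i-1}$ has a tower whose first three layers are
$$X/K_{i-1},\qquad Y/E_i,\qquad YS/Y,$$
and whose other layers are obtained by intersecting the higher terms of the old tower with $T$. Take $T_{i-1}=T$.
\end{proof}

We can now deduce Theorem A.

\begin{thm}\label{A}
If $G$ is $p$-solvable and the $p$-subgroup $A$ lies in a unique $P\in\Syl_p(G)$, then $l_p(G)\le20000\,|A|$.
\end{thm}

\begin{proof}
Let $l=l_p(G)\ge1$. By Lemmas \ref{unique}(i) and \ref{ptower}, we may replace $G$ by a solvable group with a tower of length $2l-1$ as in Lemma \ref{ptower}. Let $i$ be even and $W\in\cW_i$. Then $W$ is a $p'$-group. The image of $N_{i+1}$ in $G/\cent GW$ is a normal $p$-subgroup, so it lies in the image of $P$. By Lemma \ref{unique}(ii) and \eqref{cop}, we have $\cent WA=\cent WP=0$. Thus all $l-1$ even indices are $A$-deficient, and $l-1<20000\,|A|$ by Theorem \ref{main}.
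\end{proof}

\begin{lem}\label{ftower}
Let $G\ne1$ be solvable.
\begin{enumerate}
\item $G$ has a tower of length $h(G)$ whose layers have prime power order.
\item In any tower of length $n$, we have $h(G/\cent GW)\ge n-i$ for all $W\in\cW_i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $n=h(G)$ and $B_i=\bfF_{i-1}(G)$. Let $N_n/B_n$ be a non-trivial Sylow subgroup of $G/B_n$. Suppose that $N_{i+1}$ has been chosen and that $N_{i+1}/B_{i+1}$ is a $q$-group. To define $N_i$ we work modulo $B_i$, so that $B_{i+1}=\bfF(G)$.

Let $S\in\Syl_q(N_{i+1})$. Since $N_{i+1}=\bfF(G)S$ is not nilpotent, there is a prime $r\ne q$ with $N_i:=[\bfO_r(G),S]\ne1$. This subgroup is normal in $G=\bfF(G)\norm GS$. By coprime action, $S$ centralizes no composition factor of the $G$-module $N_i/N_i'$, whereas $\bfF(G)$ centralizes all of them.

(ii) Let $i<n$. The image of $N_{i+1}$ in $G/\cent GW$ is a non-trivial quotient of $N_{i+1}/B_{i+1}$. Hence some member of $\cW_{i+1}$ is isomorphic to a chief factor of $G/\cent GW$, and so is centralized by $\bfF(G/\cent GW)$. Now use descending induction on $i$.
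\end{proof}

We shall twice use the following theorem of Huppert \cite{H}: \emph{a solvable completely reducible linear group of degree $d$ has derived length at most $2d$.} The next result is Theorem B.

\begin{thm}\label{B}
If $G$ is solvable, $x\in G$ has order $e$, and $|\cent Gx|=m$, then $h(G)\le40000\,e\log_2m$.
\end{thm}

\begin{proof}
We may assume that $G\ne1$, so that $m\ge\max(2,e)$. Take a tower of length $n=h(G)$ whose $i$-th layer is a $p_i$-group. Let $i\le n-\lceil4e\log_2m\rceil$ and $W\in\cW_i$. By Lemma \ref{ftower}(ii) and Huppert's theorem, $\dim W\ge2e\log_2m$.

Since $|\cent{G/K}{xK}|\le m$ for every $K\trianglelefteq G$, we have $\dim\cent Wx\le\log_2m$. Let $A$ be the Hall $p_i'$-subgroup of $\langle x\rangle$. Then $x$ is unipotent on $\cent WA$, with Jordan blocks of size at most $e/|A|$. Hence
$$\dim\cent WA\le\frac e{|A|}\log_2m\le\frac{\dim W}{2|A|},$$
and $i$ is $A$-deficient.

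The subgroups $A$ that arise are $\langle x\rangle$ and at most $\log_2e$ subgroups of order at most $e/2$. Applying Theorem \ref{main} to each of them, we get
$$n\le\lceil4e\log_2m\rceil+20000\,e\left(1+\tfrac12\log_2e\right)\le40000\,e\log_2m .\qedhere$$
\end{proof}

\begin{cor}\label{locfin}
Let $G$ be a periodic locally solvable group with an element $x$ whose centralizer is finite. Then $G$ has a finite normal series with locally nilpotent factors.
\end{cor}

\begin{proof}
The group $G$ is locally finite. Each finite subgroup lies in a finite subgroup containing $x$, so by Theorem \ref{B} their Fitting heights are bounded by some $n$. Let $G_k$ be the union of the $k$-th terms of the lower Fitting series of the finite subgroups of $G$. This is a directed union, so $G_k\trianglelefteq G$ and $G_k/G_{k+1}$ is locally nilpotent. Finally, $G_0=G$ and $G_n=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

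We need two facts on linear groups. The first is a familiar counting argument.

\begin{lem}\label{basis}
Let $V$ be an irreducible module for a group $X$, let $0\ne v\in V$, and let $U$ be a subspace of $V$. The proportion of $x\in X$ with $vx\in U$ is at most $\dim U/\dim V$.
\end{lem}

\begin{proof}
Choose a basis $vx_1,\dots,vx_d$ of $V$ with $x_k\in X$. For each $x\in X$, at most $\dim U$ of the vectors $vx_kx$ lie in $U$. Now average over $x$.
\end{proof}

Part (a) of the next proof is a standard estimate for primitive solvable groups (compare \cite{MW}), which we include for completeness.

\begin{lem}\label{small}
Let $M$ be a finite faithful irreducible module for a solvable group $X$. If $b\in X$ and $\dim[M,b]=d$, then $b\in\bfF_{8d}(X)$.
\end{lem}

\begin{proof}
We may assume that $b\ne1$.

(a) We first show that $\dim M\le4d$ if $M$ is primitive. Let $Z$ be a maximal abelian normal subgroup of $X$. It acts homogeneously, so it is cyclic and $[M,z]=M$ for $1\ne z\in Z$. Let $C=\cent XZ$, and choose $F\trianglelefteq X$ maximal with $Z\le F\le C$ and $F'\le Z$. Then $\bfZ(F)=Z$. Also $\cent XF=Z$, for if $E/Z$ were a chief factor of $X$ inside $\cent XF$, then $EF$ would contradict the choice of $F$.

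Commutation embeds $F/Z$ in $\operatorname{Hom}(F/Z,Z)$, and this map is onto because $Z$ is cyclic. So an element of $C$ that centralizes $F/Z$ induces an inner automorphism of $F$, and therefore lies in $F$.

Consider in turn the cases $b\in Z$, $b\notin C$, $b\in F\setminus Z$ and $b\in C\setminus F$. In each case, one of $b$, $[b,x]$, $[b,x,y]$ is a non-trivial element of $Z$ for suitable $x,y\in X$. This element is a product of at most four conjugates of $b^{\pm1}$, whence $\dim M\le4d$.

(b) In general, $M$ is induced from a primitive module $M_0$ of a subgroup $X_0$. Choose a chain $X_0<X_1<\dots<X_r=X$ with each term maximal in the next, and let $M_t=\sum_{x\in X_t}M_0x$. Let $t$ be least such that $b$ lies in the core $K$ of $X_t$ in $X$. We claim that $\dim M_t\le4d$.

If $t=0$, a conjugate of $b$ acts non-trivially on $M_0$, and the claim follows from (a). If $t>0$, a conjugate of $b$ lies in $X_t\setminus X_{t-1}$. Now $X_t$ permutes the direct summands $M_{t-1}x$ of $M_t$ as a primitive solvable group, which is affine. So this conjugate of $b$ moves at least half of the summands. The sum of the summands that it moves has a fixed space of at most half its dimension, and the claim follows.

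The normal subgroup $K$ stabilizes each $X$-conjugate of $M_t$ and acts completely reducibly on it. By Huppert's theorem, $K$ has derived length at most $8d$. Thus $b\in K\le\bfF_{8d}(X)$.
\end{proof}

For the rest of this section, $G$ is solvable with a fixed tower of length $n$. We write $\EE$ for the average over $g\in G$. Let $\cV_i$ be the set of duals of the members of $\cW_i$.

Let $j<n$ and $V\in\cV_j$. Let $Q$ be the image of $N_{j+1}$ in $G/\cent GV$, and let $c$ be its nilpotency class. Put $D=Q$ if $c\le2$, and $D=\gamma_{c-1}(Q)$ if $c\ge3$. In the second case, $D$ is abelian and $[D,Q]\ne1$. In both cases, $D$ is a normal subgroup of $G/\cent GV$ of class at most $2$ and of order prime to $|V|$. For $\eta\in\Irr(D)$ and $b\in G$, define
$$w_\eta(b)=\begin{cases}|[D/\bfZ(\eta),b]|^{-1/2}&\text{if }\eta^b=\eta,\\ 0&\text{otherwise.}\end{cases}$$
Choose an irreducible constituent $\theta$ of the restriction to $D$ of the Brauer character of $V$, and put
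$$s_V(a)=\EE\,w_\theta(a^g)\qquad(a\in G).$$
Every other constituent is Galois conjugate to a $G$-conjugate of $\theta$, so $s_V$ does not depend on the choice of $\theta$. Clearly $0\le s_V(a)\le1=s_V(1)$. When $D$ is abelian, $s_V(a)$ is just the proportion of the weight spaces of $D$ that are stabilized by $a$.

\begin{lem}\label{trace}
Let $V\in\cV_j$ with $j<n$, and let $a\in G$ have order prime to $|V|$. Suppose that $V=U_0\oplus U_1$, where $U_0$ and $U_1$ are $N_{j+1}\langle a\rangle$-submodules with Brauer characters $\psi_0$ and $\psi_1$. Then
$$|\psi_0(a)|+|\psi_1(a)|\le s_V(a)\dim V .$$
\end{lem}

\begin{proof}
Work in $G/\cent GV$. The group $D\langle a\rangle$ has order prime to $|V|$, so on it $\psi_0$ and $\psi_1$ are afforded by unitary complex representations. Decompose these into $D$-homogeneous components. A component that is moved by $a$ contributes nothing to the trace of $a$.

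Consider a component belonging to an $a$-invariant $\eta\in\Irr(D)$. Let $\pi$ be the representation of $D\langle a\rangle$ on it, with character $\psi$, and let $T=|D|^{-1}\sum_{y\in D}\pi(a^y)$. By the Cauchy--Schwarz inequality,
$$|\psi(a)|^2=|\operatorname{tr}T|^2\le\psi(1)\operatorname{tr}(T^*T)=\frac{\psi(1)}{|D|}\sum_{y\in D}\psi([a,y]).$$
As $D$ has class at most $2$, the character $\eta$ vanishes outside $\bfZ(\eta)$. The proportion of $y\in D$ with $[a,y]\in\bfZ(\eta)$ is $w_\eta(a)^2$. Hence $|\psi(a)|\le w_\eta(a)\psi(1)$.

Writing $\varphi=\psi_0+\psi_1$, we obtain
$$|\psi_0(a)|+|\psi_1(a)|\le\sum_{\eta\in\Irr(D)}[\varphi_D,\eta]\,\eta(1)\,w_\eta(a).$$
On each $G$-orbit of constituents, $[\varphi_D,\eta]\eta(1)$ is constant and $w_\eta(a)$ has average $s_V(a)$. So the right-hand side equals $s_V(a)\dim V$.
\end{proof}

The next proposition says that, on average, an element fixing $\theta$ also fixes a prescribed vector in all but boundedly many higher layers.

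\begin{pro}\label{vectors}
Let $V\in\cV_j$ with $j<n$, and let $\theta$ be as above. For $j<i\le n$ there are modules $V_i\in\cV_i$ and vectors $0\ne v_i\in V_i$ with the following property. For $b\in G$, put $e_i(b)=0$ if $v_ib=v_i$, and $e_i(b)=1$ otherwise. Then, for every $a\in G$,
$$\sum_{i=j+1}^n\EE\big[w_\theta(a^g)e_i(a^g)\big]\le36 .$$
\end{pro}

\begin{proof}
(a) Let $H$ be the stabilizer of $\theta$ in $G$. Call an index $i>j$ \emph{covered} if $N_i\le HB_i$, and \emph{open} otherwise. We construct recursively an irreducible quotient $M_i$ of the $H$-module $L_i=N_i/N_i'B_i$.

Suppose first that $i$ is open. As $N_i/B_i$ is nilpotent, $(N_i\cap HB_i)N_i'$ is a proper $H$-invariant subgroup of $N_i$. Let $R_i$ be a maximal proper $H$-invariant subgroup of $N_i$ containing it, and put $M_i=N_i/R_i$.

Suppose next that $i=j+1$ is covered. Since $B_{j+1}\le\cent GV\le H$, the normal subgroup $Q$ fixes $\theta$, and hence all its $G$-conjugates and Galois conjugates. If $D$ is abelian, this forces $[D,Q]=1$. Therefore $c\le 2$ and $D=Q$. If $\theta$ is non-linear, let $M_i$ be an irreducible quotient of the $H$-module $Q/\bfZ(\theta)$. If $\theta$ is linear, then $\theta\ne1_Q$ by \eqref{cop}, and we let $M_i$ be a quotient of prime order of $Q/\ker\theta$; here $H$ acts trivially on $M_i$. In both cases,
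\begin{equation}\label{base}
w_\theta(b)\le|[M_{j+1},b]|^{-1/2}\qquad\text{for all }b\in H .
\end{equation}

Finally, suppose that $i>j+1$ is covered, so that $N_i=(H\cap N_i)B_i$. The $H$-module $M_{i-1}$ is a composition factor of the restriction of some $W\in\cW_{i-1}$. So $H\cap B_i$ centralizes $M_{i-1}$, while $H\cap N_i$ does not, by \eqref{cop}. Thus the image of $H\cap N_i$ in $H/\cent H{M_{i-1}}$ is a non-trivial normal subgroup, which is $H$-isomorphic to a quotient of $N_i/B_i$. Let $M_i$ be a quotient of this image that is a chief factor of $H/\cent H{M_{i-1}}$. Then
\begin{equation}\label{fit}
\cent H{M_i}/\cent H{M_{i-1}}\ \ge\ \bfF\big(H/\cent H{M_{i-1}}\big).
\end{equation}

(b) Inflate a non-trivial linear character of $M_i$ to $\mu_i\in\Irr(L_i)$. Let $V_i$ be an irreducible quotient of the $G$-submodule of $\Irr(L_i)$ generated by $\mu_i$, and let $v_i$ be the image of $\mu_i$. Then $V_i\in\cV_i$, $v_i\ne0$, and $\cent H{M_i}$ fixes $v_i$.

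Given $i$, let $t$ be the largest open index with $t\le i$, or $t=j+1$ if there is none. Put $k=i-t$. Suppose that $b\in H$ and $e_i(b)=1$. Then $b$ does not centralize $M_i$. By \eqref{fit}, applied $k$ times, the image of $b$ in $H/\cent H{M_t}$ lies outside the $k$-th Fitting subgroup. So Lemma \ref{small} gives $8\dim[M_t,b]>k$, and hence
\begin{equation}\label{big}
|[M_t,b]|\ge d_k:=2^{\lfloor k/8\rfloor+1}.
\end{equation}

(c) Put $\beta_i=\EE[w_\theta(a^g)e_i(a^g)]$. If $t=j+1$ is covered, then $\beta_i\le d_k^{-1/2}$ by \eqref{base} and \eqref{big}.

Now let $t$ be open, and put $J_t=HN_t$ and $K_t=HR_t$. Since $K_t\cap N_t=R_t$, the cosets of $K_t$ in $J_t$ can be identified with $M_t$, compatibly with the action of $H$. So an element $b\in H$ fixes the proportion $1/|[M_t,b]|$ of these cosets. This is also the proportion of its $J_t$-class $\mathcal C$ that lies in $K_t$. If $b$ satisfies \eqref{big}, we get
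$$|\mathcal C\cap K_t|\le\frac{|\mathcal C\setminus K_t|}{d_k-1}.$$
Sum this over the $J_t$-classes in $a^G$ that contain such an element $b$. We obtain $\beta_i\le\delta_t/(d_k-1)$, where $\delta_t$ is the proportion of $a^G$ lying in $J_t\setminus K_t$.

If $t<t'$ are open, then $J_t\le HB_{t'}\le K_{t'}$. So the sets $J_t\setminus K_t$ are pairwise disjoint, and $\sum_t\delta_t\le1$. Since the pair $(t,k)$ determines $i$, we conclude that
$$\sum_i\beta_i\le\sum_{k\ge0}d_k^{-1/2}+\sum_{k\ge0}\frac1{d_k-1}\le20+16 .\qedhere$$
\end{proof}

Next we compare $s_V$ with $s_{V_i}$. Part (a) of the proof is a form of the usual energy increment argument for conditional expectations.

\begin{pro}\label{growth}
Keep the notation of Proposition \ref{vectors}, let $\varphi_i$ be the Brauer character of $V_i$, and let $a\in G$. There are numbers $\lambda_i(a)\ge0$, for $j<i<n$, with sum at most $912$, such that
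$$s_{V_i}(a)\ \ge\ \frac32\,s_V(a)-\frac{\re\varphi_i(a)}{\varphi_i(1)}-\lambda_i(a)$$
whenever the order of $a$ is prime to $|V_i|$.
\end{pro}

\begin{proof}
(a) For $K\trianglelefteq G$, define
$$\rho_K(g)=\frac1{|K|}\sum_{y\in K}w_\theta(a^{yg}).$$
This function is constant on the cosets of $K$, takes values in $[0,1]$, and has average $s_V(a)$.

Let $K\le L$ be normal in $G$. Consider a coset of $L$ on which $\rho_L$ has the value $r$, and let $u$ be the average of $\sqrt{\rho_K}$ over this coset. Then $u\le\sqrt r\le1$, and the average of $(\sqrt r-\sqrt{\rho_K})^2$ over the coset is $2\sqrt r(\sqrt r-u)$. Hence
$$\EE\big(\sqrt{\rho_L}-\sqrt{\rho_K}\big)^2\le2\big(\EE\sqrt{\rho_L}-\EE\sqrt{\rho_K}\big).$$
Telescoping along the tower, we see that the numbers
$$\epsilon_i=\EE\big(\sqrt{\rho_{N_{i+1}}}-\sqrt{\rho_{B_{i+1}}}\big)^2$$
have sum at most $2$. Let $\beta_i=\EE[w_\theta(a^g)e_i(a^g)]$, and put $\lambda_i(a)=24(\beta_i+\epsilon_i)$. By Proposition \ref{vectors}, the sum of the $\lambda_i(a)$ is at most $24\cdot38=912$.

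Fix $i$, and write $N=N_{i+1}$ and $B=B_{i+1}$. As $B$ centralizes $V_i$, the function $g\mapsto e_i(a^g)$ is constant on the cosets of $B$. Thus $\EE[\rho_B(g)e_i(a^g)]=\beta_i$. Since $\rho_N\le2\rho_B+2(\sqrt{\rho_N}-\sqrt{\rho_B})^2$, it follows that
\begin{equation}\label{mart}
\EE\big[\rho_N(g)e_i(a^g)\big]\le2(\beta_i+\epsilon_i).
\end{equation}

(b) Assume that the order of $a$ is prime to $|V_i|$. By \eqref{cop} and Maschke's theorem, $V_i$ is a direct sum of irreducible $N\langle a\rangle$-modules. Let $U_0$ be the sum of those summands $U$ with $\dim\cent Ua\ge\frac78\dim U$, and let $U_1$ be the sum of the others. Let $\psi_0,\psi_1$ be their Brauer characters, and put $f=\dim U_0/\dim V_i$.

We have $\re\psi_0(a)\ge\frac34\dim U_0$, and
$$|\psi_0(a)|+|\psi_1(a)|\ge2\re\psi_0(a)-\re\varphi_i(a).$$
So Lemma \ref{trace} yields
\begin{equation}\label{lower}
s_{V_i}(a)\ge\frac32f-\frac{\re\varphi_i(a)}{\varphi_i(1)} .
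\end{equation}

(c) Let $\Gamma=\{g\in G\mid v_ig^{-1}\in U_0\}$. This is a union of cosets of $N$, and $|\Gamma|\le f|G|$ by Lemma \ref{basis}.

Let $g\notin\Gamma$. Then $v_ig^{-1}$ has a non-zero projection $v$ to one of the irreducible summands $U$ of $U_1$. If $y\in N$ and $e_i(a^{yg})=0$, then $a$ fixes $v_ig^{-1}y^{-1}$, and so $vy^{-1}\in\cent Ua$. The proportion of $y\in N$ with $vy^{-1}\in\cent Ua$ is the same as the proportion of such $y\in N\langle a\rangle$. By Lemma \ref{basis}, it is less than $7/8$.

Thus $e_i(a^g)$ has average greater than $1/8$ on every coset of $N$ outside $\Gamma$. Using \eqref{mart}, we get
$$s_V(a)=\EE\rho_N\le f+8\,\EE\big[\rho_N(g)e_i(a^g)\big]\le f+16(\beta_i+\epsilon_i).$$
Together with \eqref{lower}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $i<n$, put
$$\sigma_i=\max_{V\in\cV_i}\ \sum_{a\in A}s_V(a),$$
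so that $1\le\sigma_i\le|A|$. Fix $j<n$, choose $V\in\cV_j$ attaining $\sigma_j$, and apply Propositions \ref{vectors} and \ref{growth}. Note that the modules $V_i$ do not depend on $a$. The numbers $\Lambda_i=\sum_{1\ne a\in A}\lambda_i(a)$ have sum at most $912|A|$.

Let $i>j$ be $A$-deficient. By coprimeness, the fixed spaces of $A$ on $V_i$ and on its dual have the same dimension. Hence
$$\sum_{1\ne a\in A}\frac{\re\varphi_i(a)}{\varphi_i(1)}=\frac{|A|\dim\cent{V_i}A}{\dim V_i}-1\le-\frac12 .$$
Summing the inequality of Proposition \ref{growth} over $1\ne a\in A$, we obtain
\begin{equation}\label{step}
\sigma_i\ge1+\frac32(\sigma_j-1)+\frac12-\Lambda_i=\frac32\sigma_j-\Lambda_i .
\end{equation}

For $k\ge0$, let $I_k$ be the set of $A$-deficient indices $i$ with $(5/4)^k\le\sigma_i<(5/4)^{k+1}$. Suppose that $I_k\ne\emptyset$, so that $(5/4)^k\le|A|$, and take $j=\min I_k$. By \eqref{step}, every other $i\in I_k$ satisfies $\Lambda_i>\frac14(5/4)^k$. Therefore
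$$|I_k|\le1+3648\,|A|(4/5)^k\le3649\,|A|(4/5)^k .$$
Summing over $k$, we find that at most $18245\,|A|$ indices are $A$-deficient.
\end{proof}

\section{Unique Sylow Overgroups in Arbitrary Finite Groups}

To prove Theorem C, we have to bound the number of non-abelian layers of $G$. We count them as in \cite{KS}.

Let $R$ be the largest $p$-solvable normal subgroup of $G$. If $R<G$, then the socle $N/R$ of $G/R$ is a direct product of non-abelian simple groups of order divisible by $p$. Let $K$ be the kernel of the action of $G$ on the set of these simple factors. Define $\ell(G)=0$ if $R=G$, and $\ell(G)=1+\ell(G/K)$ otherwise.

Since outer automorphism groups of simple groups are solvable, $K/N$ is solvable. Hence $G$ has a normal series in which $\ell(G)$ factors are direct products of non-abelian simple groups, and the other factors, at most $\ell(G)+1$ in number, are $p$-solvable.

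We use the following result of Guralnick, Malle and Navarro \cite[Corollary 1.2]{GMN}: \emph{if $S$ is a non-abelian simple group, $p$ is an odd prime dividing $|S|$, and $Q\in\Syl_p(S)$, then $\norm SQ>Q\cent SQ$.} The proof of part (ii) below is the product over a transversal from \cite[\S 2]{GNT}, applied to a subgroup.

\begin{pro}\label{layers}
Let $G$ be a finite group and $P\in\Syl_p(G)$.
\begin{enumerate}
\item If $p$ is odd, then $P$ lies in a $p$-solvable subgroup $T$ with $l_p(T)\ge\ell(G)$.
\item If a cyclic subgroup $A\le P$ of order $p^k$ lies in no other Sylow $p$-subgroup, then $\ell(G)\le k$.
\end{enumerate}
\end{pro}

\begin{proof}
We use induction on $|G|$. In both parts we may assume that $\ell(G)>0$ and $R=1$. Write $N=S_1\times\dots\times S_r$ with the $S_u$ simple, and put $Q=P\cap N$ and $Q_u=P\cap S_u$.

(i) By induction, $PK/K$ lies in a $p$-solvable subgroup $T_1/K$ of $p$-length at least $\ell(G)-1$. Let $T=\norm{T_1}Q$. Then $P\le T$ and $TN=T_1$. As $\norm NQ$ and $T_1/N$ are $p$-solvable, so is $T$.

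Let $E=\bfO_{p',p}(T)$. Since $Q\trianglelefteq T$, the group $\bfO_{p'}(T)$ centralizes $Q$. So
$$[E,\norm NQ]\le E\cap N\le Q\cent NQ .$$
Thus $E$ centralizes
$$\norm NQ/Q\cent NQ=\prod_{u}\norm{S_u}{Q_u}/Q_u\cent{S_u}{Q_u}.$$
All these factors are non-trivial, so $E$ normalizes every $S_u$. Hence $E\le K$, and $l_p(T)\ge1+l_p(T_1/K)\ge\ell(G)$.

(ii) Suppose that $A\cap K=1$. Then the cyclic $p$-group $A$ has a regular orbit on the simple factors, say that of $S_1$. Choose $Y\in\Syl_p(S_1)$ with $Y\ne Q_1$. Then $\prod_{a\in A}Y^a$ is a $p$-group normalized by $A$, so it lies in $P$. This contradicts the choice of $Y$. Hence $A\cap K\ne1$, and we conclude by Lemma \ref{unique}(i) and induction.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition \ref{layers}, Lemma \ref{unique}(i) and Theorem A, we have $\ell(G)\le20000\,|A|$. Let $X/Y$ be one of the $p$-solvable factors of the normal series described above. Applying Lemma \ref{unique}(i) and Theorem A to $XA/Y$, we get $l_p(X/Y)\le20000\,|A|$. Refining each such factor by its upper $p$-series gives the required series.
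\end{proof}

\begin{thebibliography}{GMN}

\bibitem[D]{D} E.~C. Dade, Carter subgroups and Fitting heights of finite solvable groups, \emph{Illinois J. Math.} \textbf{13} (1969), 449--514.

\bibitem[GMN]{GMN} R.~M. Guralnick, G. Malle and G. Navarro, Self-normalizing Sylow subgroups, \emph{Proc. Amer. Math. Soc.} \textbf{132} (2004), 973--979.

\bibitem[GNT]{GNT} R.~M. Guralnick, G. Navarro and P.~H. Tiep, Finite groups with odd Sylow normalizers, arXiv:1602.04797.

\bibitem[HH]{HH} P. Hall and G. Higman, On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem, \emph{Proc. London Math. Soc.} (3) \textbf{6} (1956), 1--42.

\bibitem[HI]{HI} B. Hartley and I.~M. Isaacs, On characters and fixed points of coprime operator groups, \emph{J. Algebra} \textbf{131} (1990), 342--358.

\bibitem[HT]{HT} B. Hartley and V. Turau, Finite soluble groups admitting an automorphism of prime power order with few fixed points, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{102} (1987), 431--441.

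\bibitem[H]{H} B. Huppert, Lineare aufl\"osbare Gruppen, \emph{Math. Z.} \textbf{67} (1957), 479--518.

\bibitem[K]{K} E.~I. Khukhro, On finite soluble groups with almost fixed-point-free automorphisms of noncoprime order, \emph{Siberian Math. J.} \textbf{56} (2015), 541--548.

\bibitem[KN]{KN} E.~I. Khukhro and V.~D. Mazurov (eds.), \emph{Unsolved Problems in Group Theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem[KS]{KS} E.~I. Khukhro and P. Shumyatsky, Nonsoluble and non-$p$-soluble length of finite groups, \emph{Israel J. Math.} \textbf{207} (2015), 507--525.

\bibitem[MW]{MW} O. Manz and T.~R. Wolf, \emph{Representations of Solvable Groups}, Cambridge University Press, 1993.

\bibitem[M]{M} A. Moret\'o, Alperin's main problem of block theory, arXiv:2605.11988.

\bibitem[R]{R} A. Rae, Sylow $p$-subgroups of finite $p$-soluble groups, \emph{J. London Math. Soc.} (2) \textbf{7} (1973), 117--123.

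\bibitem[Th]{Th} J.~G. Thompson, Automorphisms of solvable groups, \emph{J. Algebra} \textbf{1} (1964), 259--267.

\bibitem[Tu]{Tu} A. Turull, Fitting height of groups and of fixed points, \emph{J. Algebra} \textbf{86} (1984), 555--566.

\end{thebibliography}

\end{document}
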